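# Global well-posedness of planar thermoviscoelasticity with constant heat capacity, and defect-free solutions in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical Kelvin–Voigt system with inertia, thermal expansion, viscous heating and constant heat capacity. In two dimensions, where the system is energy-critical, every finite-energy datum generates a unique global strong solution. This solution obeys a smoothing estimate depending only on the energy, is classical for smooth data, and converges exponentially to equilibrium. In three dimensions, and in all dimensions for isotropic thermal expansion, we prove an $L\log L$ estimate for the temperature. It removes the concentration defect from the known weak solutions.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded, connected, smooth domain. The displacement $u$, velocity $v$ and temperature $\theta\ge0$ satisfy

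$$
\begin{aligned}
&u_t=v,\qquad v_t=\operatorname{div}(\mathbb D\nabla v+\mathbb C\nabla u-\theta B),\\
&\theta_t=\Delta\theta+h,\qquad h:=q-\theta B:\nabla v,\qquad q:=\mathbb D\nabla v:\nabla v,\\
&u=v=0,\quad \partial_\nu\theta=0\quad\text{on }\partial\Omega .
\end{aligned}\tag{1}
$$

Here $B$ is a constant symmetric matrix, and $\mathbb D,\mathbb C$ are constant symmetric linear maps on $\mathbb R^{n\times n}$ with

$$\mathbb D\Xi:\Xi\ge c|\Xi+\Xi^T|^2,\qquad \mathbb C\Xi:\Xi\ge c|\Xi+\Xi^T|^2,\qquad c>0.\tag{2}$$

Any constant heat capacity and conductivity reduce to (1) by rescaling $\theta$ and $x$. The setting includes general anisotropic materials and the prototype $(\star)$ of Winkler [W]. The energy of $U=(u,v,\theta)$ is

$$E(U)=\int_\Omega\Big(\tfrac12|v|^2+\tfrac12\mathbb C\nabla u:\nabla u+\theta\Big).$$

### Previous results

Dafermos and Hsiao [D, DH] obtained global smooth large-data solutions in one dimension in 1982. For $n\ge2$, regular solutions have been known in the following cases:

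- locally in time [BB];
- for small data [S], or in a spherically symmetric setting [G];
- when the constant heat capacity is replaced by a growing one, such as $\theta^\omega$ with $\frac12<\omega\le1$ [PZ1, PZ2, GZ].

The weak theories in [BG, R, MG1] also modify the constitutive laws.

The first general large-data result for (1) itself is due to Winkler [W]. He constructs generalized solutions in which the heat equation is replaced by renormalized inequalities. Their uniqueness and regularity are not established, even for $n=2$, and they stabilize in weak senses without a rate. For $n\ge3$ the momentum equation contains a defect measure, and decay of $u$ is not obtained. Fricke [F] has since proved positive lower bounds for their temperature.

The same defect appears for the inviscid model in Cieślak–Muha–Trifunović [CMT], whose Remark 1.1(2) raises the problem of removing it. See also [MG2] for that model.

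### New results

Set

$$X=H_0^1\times L^2\times L^1,\qquad X_+=\{U\in X:\theta\ge0\},\qquad Y=H_0^1\times H_0^1\times L^2 .$$

A *strong solution* on $[0,T)$ is a function $U\in C([0,T);X_+)\cap C((0,T);Y)$ that satisfies the equations (1) weakly for $t>0$. Equivalently, it satisfies Duhamel's formulas starting from every positive time; note that $h\in C((0,T);L^1)$. Testing with $v$ and $1$ shows that strong solutions conserve energy.

A solution is *classical* on $[0,T]$ if

$$u\in C([0,T];C^2(\bar\Omega)),\qquad \theta\in C^{2,1}(\bar\Omega\times[0,T]),$$
$$v\in C([0,T];C^1(\bar\Omega))\cap H^1(0,T;L^2)\cap C^{2,1}(\bar\Omega\times(0,T]).$$

**Theorem 1.** *Let $n=2$, $U_0\in X_+$ and $E=E(U_0)$.*

*(a) There is a unique global strong solution with $U(0)=U_0$. The map $U_0\mapsto U$ is continuous from $X_+$ to $C([0,T];X)$ for every $T$.*

*(b) With $C=C(\Omega,\mathbb D,\mathbb C,B)$,*
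$$\|U(t)\|_Y\le \exp\big(e^{C(1+E)}\big)\,(1+t^{-1/2})\qquad\text{for all }t>0.\tag{3}$$

*(c) If $u_0,v_0,\theta_0\in C^3(\bar\Omega)$ satisfy the boundary conditions, the solution is classical on every $[0,T]$.*

*(d) There are $K,\lambda>0$, depending on the solution, such that*
$$\|U(t)-(0,0,E/|\Omega|)\|_Y\le Ke^{-\lambda t}\qquad\text{for } t\ge1.$$

In any dimension, call $U$ an *entropy solution* if the following hold.

- $U\in L^\infty(0,\infty;X_+)$, $\ln\theta\in L^\infty(0,\infty;L^1)$, and $E(U(t))\le E(U_0)$ for a.e. $t$.
- The distribution $\mathbb D^{1/2}\nabla v$ is a function, and $|\nabla\ln\theta|^2+q/\theta\in L^1(\Omega\times(0,\infty))$.
- The first line of (1) holds in distributions, with no defect measure and with initial values $u_0,v_0$.
- For all $0\le\varphi\in C_c^1(\bar\Omega\times[0,\infty))$,

$$-\iint\varphi_t\ln\theta-\int\varphi(0)\ln\theta_0\ \ge\ \iint\Big[\Big(|\nabla\ln\theta|^2+\frac q\theta\Big)\varphi+(Bv-\nabla\ln\theta)\cdot\nabla\varphi\Big].\tag{4}$$

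**Theorem 2.** *Let $n\in\{2,3\}$, or let $n\ge4$ and $B$ be invertible. Here $\mathbb D$ need only be positive semidefinite. Let $U_0\in X_+$ with $\ln\theta_0\in L^1$.*

*(a) There is a global entropy solution such that, for each compact $\Omega'\subset\Omega$,*
$$\sup_{t\ge0}\int_t^{t+1}\!\!\int_{\Omega'}\theta\ln(1+\theta)<\infty.\tag{5}$$

*(b) There is a constant $\theta_\infty>0$ with $\int_t^{t+1}\int_{\Omega'}|\theta-\theta_\infty|\to0$ as $t\to\infty$. If $B$ is invertible, this also holds with $\Omega'=\Omega$. If $\mathbb D$ satisfies (2), then $u(t)\to0$ in $L^2(\Omega)$.*

*(c) Every entropy solution coincides with a classical solution having the same data and strictly positive temperature, as long as the latter exists.*

The proof of Theorem 2 uses Winkler's approximation scheme. It therefore shows that his solutions of (1) are "integrable" in the sense of [W, Definition 2.1]. For $\mathbb D=0$ it gives defect-free solutions of the model in [CMT] on smooth domains. Global smoothness for $n=3$ is not settled here.

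### Ideas and credit

Apart from the elastic term, (1) is invariant under $(v,\theta)\mapsto(\lambda v,\lambda^2\theta)(\lambda x,\lambda^2t)$. For $n=2$ this scaling preserves the energy, so energy conservation alone does not prevent concentration.

Our key observation is that, for a suitable $\beta$ and every $T$,
$$t\mapsto\int_\Omega\frac{\theta}{1+\beta(T-t)\theta}$$
is nondecreasing, with a coercive, scale-invariant production rate. The production must be small on one of boundedly many dyadic time intervals before $T$. This controls temperatures below $(T-t)^{-1}$. An entropy estimate at the same scale then controls all higher temperatures.

For Theorem 2, we test the entropy balance with a heat potential of the temperature itself.

Several ingredients have precedents:

- The inequality $h\ge-C\theta^2$ is a known tool for positivity; see [F].
- The integration by parts in (13) follows [W].
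- Counting scales against a critical norm is in the spirit of Escauriaza–Seregin–Šverák [ESS] and Tao [T].
- Lemma 5 is a form of Trudinger's inequality, proved by De Giorgi truncation.
- Section 4 uses Kato's time-weighted norms and Brezis's compactness argument for uniqueness [Br].
- The variable $w$ below is a variant of the Andrews–Pego–Rybka transformation.
- Theorem 2(c) is the standard relative entropy argument; compare [FN, CMT].

## 2. Local theory

In Sections 2–6, $n=2$. Unless stated otherwise, $C$ depends only on $\Omega,\mathbb D,\mathbb C,B$, while $C_E$ may also depend on an upper bound for the energy.

By Korn's inequality, $A=-\operatorname{div}\mathbb D\nabla$ is positive and self-adjoint on $L^2$, with form domain $H_0^1$ and domain $H^2\cap H_0^1$. The operator $R=A^{-1}(-\operatorname{div}\mathbb C\nabla)$ is bounded on $H_0^1$.

Let $S(t)=e^{-tA}$. For $0<t\le2$, the spectral theorem and interpolation give

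$$
\begin{aligned}
\|S(t)f\|_{H^1}&\le Ct^{-1/2}\|f\|_2,&\|\nabla S(t)f\|_4&\le Ct^{-1/4}\|f\|_{H_0^1},\\
\|S(t)B\nabla f\|_2&\le Ct^{-1/2}\|f\|_2,&\|S(t)B\nabla f\|_{H^1}&\le Ct^{-3/4}\|f\|_{H^{1/2}} .
\end{aligned}\tag{6}
$$

The last bound interpolates between $Ct^{-1}\|f\|_2$ and $Ct^{-1/2}\|f\|_{H^1}$.

The Neumann heat semigroup $P(t)$ satisfies, for $0<t\le2$, $1\le p\le2$ and $0\le\sigma\le1$,

$$
\begin{gathered}
\|P(t)f\|_{H^\sigma}\le Ct^{-\frac\sigma2-\frac1p+\frac12}\|f\|_p,\qquad
\|\nabla P(t)f\|_p\le Ct^{-\frac32+\frac1p}\|f\|_1,\\
\|P(t)\operatorname{div}F\|_p\le Ct^{-1/2}\|F\|_p .
\end{gathered}\tag{7}
$$

Here $P(t)\operatorname{div}$ denotes the adjoint of $-\nabla P(t)$.

**Lemma 1 (chain rule).** *Let $\theta\in C([a,b];L^1)$ be a mild Neumann solution of $\theta_t=\Delta\theta+h$ with $h\in L^1(\Omega\times(a,b))$. Let $G(t,\xi)$ be smooth and concave in $\xi$, with $|G_\xi|\le C$ and $|G_t|\le C(1+|\xi|)$. Then, evaluating at $\xi=\theta$,*

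$$G|_{t=b}\ge P(b-a)\,G|_{t=a}+\int_a^bP(b-s)(G_t+G_\xi h)\,ds,$$
$$\Big[\int G\Big]_a^b\ge\int_a^b\!\!\int\big(G_t+G_\xi h+|G_{\xi\xi}||\nabla\theta|^2\big).$$

*Proof.* For smooth solutions this is the chain rule. Approximate $\theta(a)$ and $h$ in $L^1$ by smooth, compactly supported functions. By (7), the solutions converge in $C_tL^1\cap L^1_tW^{1,1}$. Pass to the limit, using Fatou's lemma for the gradient term. ∎

We will apply this to functions $G$ given on a half-line containing the range of $\theta$, extended concavely to $\mathbb R$.

The variable $w=v+Ru$ solves $w_t+Aw=Rv-B\nabla\theta$. The mechanical equations are therefore equivalent to

$$v(t)=S(t)(v_0+Ru_0)-Ru(t)+\int_0^tS(t-s)(Rv-B\nabla\theta)\,ds,\qquad u(t)=u_0+\int_0^tv.\tag{8}$$

**Lemma 2.** *Let $0\le\gamma\le\frac12$ and $\tau\le1$, and let $u_0,v_0,\theta$ be given. If the right side below is finite, then (8) has a unique solution for which the left side is finite, and*

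$$\sup_{t\le\tau}t^\gamma\big(\|u\|_{H^1}+\|v\|_{H^1}\big)\le C\sup_{t\le\tau}t^\gamma\big(\|u_0\|_{H^1}+\|S(t)v_0\|_{H^1}+t^{1/4}\|\theta(t)\|_{H^{1/2}}\big).$$

*Proof.* Equation (8) is a linear Volterra equation for $v$ with a bounded kernel on $H_0^1$. Call the supremum on the right $M$. Since $\int_0^t(t-s)^{-3/4}s^{-\gamma-1/4}ds\le Ct^{-\gamma}$, (6) gives
$$\|v(t)\|_{H^1}\le CMt^{-\gamma}+C\int_0^t\|v\|_{H^1}.$$
Picard iteration and Gronwall's inequality finish the proof. ∎

Define

$$N(U;t)=\|U(t)\|_Y+t^{1/4}\|\theta(t)\|_{H^{1/2}},$$
$$M_\gamma(U_0,\tau)=\sup_{t\le\tau}t^\gamma\big(\|u_0\|_{H^1}+\|S(t)v_0\|_{H^1}+\|\theta_0\|_2\big).$$

**Lemma 3.** *(i) Each $U_0\in Y\cap X_+$ generates a strong solution in $C([0,\tau];Y)$, with $\tau=c(1+\|U_0\|_Y)^{-2}$. Strong solutions in a bounded subset of $C([0,T];Y)$ depend Lipschitz continuously on their data in $Y$.*

*(ii) There is $\epsilon_0>0$ with the following property. If $U\in C([0,T];Y)$ is a strong solution, $T\le\tau\le1$, and $M_{1/4}(U(0),\tau)\le\epsilon_0\tau^{-1/4}$, then*
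$$T^{1/4}\|U(T)\|_Y\le C\tau^{-1/4}.$$

*Proof.* First regard $h$ as a given source. For $\gamma\in\{0,\frac14\}$, (7) and Lemma 2 yield

$$\sup_{t\le\tau}t^\gamma N(U;t)\le CM_\gamma(U_0,\tau)+C\tau^{\frac12-\gamma}\sup_{t\le\tau}t^{2\gamma}\|h(t)\|_1.\tag{9}$$

For $h\in C_tL^1$ this linear solution belongs to $C([0,\tau];Y)$. At $t=0$ one uses that $t^{1/4}\|P(t)\theta_0\|_{H^{1/2}}\to0$.

The map $U\mapsto q-\theta_+B:\nabla v$ sends the ball of radius $K$ in $Y$ into $L^1$, with bound $CK^2$ and Lipschitz constant $CK$. Thus (9) with $\gamma=0$ gives a contraction for $h\in C([0,\tau];L^1)$.

The resulting source is nonnegative where $\theta<0$. Lemma 1, with a concave $G$ vanishing on $[0,\infty)$ and negative elsewhere, shows that $\theta\ge0$. Applying (9) to differences on successive short intervals proves Lipschitz dependence.

For (ii), the function $\rho(t)=\sup_{s\le t}s^{1/4}\|U(s)\|_Y$ is continuous and vanishes at $0$. By (9) it satisfies $\rho\le CM_{1/4}+C\tau^{1/4}\rho^2$. If $\epsilon_0$ is small, continuity forces $\rho\le2CM_{1/4}$. ∎

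## 3. The a priori estimate

By (2) and the symmetry of $B$, we have $|B:\nabla v|\le C\sqrt q$. Fix $\beta\ge1$ such that, pointwise,

$$h\ge\tfrac12q-(\beta-\tfrac12)\theta^2.\tag{10}$$

**Lemma 4.** *A strong solution on $[0,T)$, $T<\infty$, with energy $E$ satisfies*

$$\int_0^T\!\!\int_\Omega\frac{q+\theta^2}{(1+\beta(T-t)\theta)^2}\le2E,\tag{11}$$

$$\theta(t)\ge P(t-s)\frac{\theta(s)}{1+\beta(t-s)\theta(s)}\qquad(0\le s<t<T).\tag{12}$$

*For each $\tau>0$ and each interval $I\subset[0,T)$ of length at most $\tau$,*

$$\int_I\|\nabla\ln(1+\tau\theta)\|_2^2\,dt\le2(1+|B|^2)E\tau.\tag{13}$$

*Proof.* Let $G=\xi/(1+\beta(T-t)\xi)$. It is concave on $\xi\ge0$, and
$$G_\xi=(1+\beta(T-t)\xi)^{-2},\qquad G_t=\beta\xi^2G_\xi.$$
By (10),
$$G_t+G_\xi h\ge\tfrac12(q+\theta^2)G_\xi .$$
Since $0\le\int G\le E$, Lemma 1 on compact subintervals of $(0,T)$ gives (11). The pointwise inequality of Lemma 1, with terminal time $t$ in place of $T$, gives (12).

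Now put $\ell=\ln(1+\tau\theta)$. Lemma 1 shows that $\nabla\ell\in L^2$ locally in time, and that in integrated form

$$
\begin{aligned}
\frac d{dt}\int\ell&\ge\|\nabla\ell\|_2^2-\int(1-e^{-\ell})B:\nabla v\\
&=\|\nabla\ell\|_2^2+\int e^{-\ell}\,v\cdot B\nabla\ell\ \ge\ \tfrac12\|\nabla\ell\|_2^2-|B|^2E .
\end{aligned}
$$

As $0\le\int\ell\le\tau E$, this proves (13). ∎

The next inequality has no additive constant, which is essential at small scales.

**Lemma 5.** *If $z\ge0$ and $\|\ln(1+z)\|_{H^1}^2\le K$, then*
$$\int_\Omega(z^2+z^4)\le e^{C(1+K)}\int_\Omega\frac{z^2}{(1+z)^2}.$$

*Proof.* Let $\ell=\ln(1+z)$. For $k\ge1$ put
$$\mu_k=|\{\ell>k\}|,\qquad f_k=\min\{(\ell-k)_+,1\},\qquad a_k=\|f_k\|_{H^1}^2.$$
Then $\sum a_k\le K$. The planar embedding $W^{1,1}\subset L^2$ gives
$$\mu_{k+1}\le\|f_k\|_2^2\le C\|f_k\|_{W^{1,1}}^2\le C\mu_ka_k .$$
Hence $\mu_{k+1}\le\mu_1C^ka_1\cdots a_k\le\mu_1(CK)^k/k!$, and
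$$\int_{\{\ell>1\}}(1+z)^4\le\sum_{k\ge0}e^{4(k+2)}\mu_{k+1}\le\mu_1e^{8+Ce^4K}.$$
Finally, $\mu_1\le4\int z^2/(1+z)^2$, and on $\{\ell\le1\}$ we have $z^2+z^4\le e^4z^2/(1+z)^2$. ∎

**Proposition 6.** *Every strong solution satisfies (3) throughout its interval of existence.*

*Proof.* Fix a time $T>0$ in that interval, and assume $E>0$. Let $\delta\in(0,1)$, to be chosen, and set
$$\tau_0=\min\Big\{T,\frac\delta{1+E}\Big\},\qquad\tau_j=2^{-j}\tau_0,\qquad I_j=(T-\tau_j,\,T-\tau_j/2).$$

*Step 1: a good time.* The intervals $I_j$ are disjoint, so (11) gives
$$\sum_{j\ge0}\int_{I_j}\int_\Omega\frac{q+\theta^2}{(1+\tau_j\theta)^2}\le2\beta^2E .$$
For some $j\le12\beta^2E/\delta$, the $j$-th term is at most $\delta/6$. Write $\tau=\tau_j$ and $z=\tau\theta$. By Chebyshev's inequality and (13), each of the conditions

$$\int_\Omega\frac{q+\theta^2}{(1+z)^2}\le\frac\delta\tau,\qquad\|\nabla\ln(1+z)\|_2^2\le12(1+|B|^2)E\tag{14}$$

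fails on a subset of $I_j$ of measure at most $\tau/6$. Since $|I_j|=\tau/2$, both hold at some $t_0\in I_j$.

*Step 2: the temperature at $t_0$.* We have $\|\ln(1+z)\|_2^2\le\int z\le E$ and $\int z^2/(1+z)^2\le\delta\tau$. Lemma 5 gives
$$\int(z^2+z^4)\le\Lambda\delta\tau,\qquad\Lambda=e^{C(1+E)},$$
where $\Lambda$ does not depend on $\delta$. Choose $\delta=\epsilon^2/\Lambda$ with $\epsilon\in(0,1)$. Then
$$\|\theta(t_0)\|_2\le\epsilon\tau^{-1/2},\qquad\|z\|_4\le\tau^{1/4}.$$
By the choice of $\tau_0$, also $\|u(t_0)\|_{H^1}\le C\sqrt E\le C\epsilon\tau^{-1/2}$.

*Step 3: the velocity at $t_0$.* Let $f=v(t_0)$ and $0<s\le\tau$. Self-adjointness of $A$, (14) and (6) give

$$
\begin{aligned}
\|S(s)f\|_{H^1}^2&\le C\int\mathbb D\nabla f:\nabla S(2s)f\\
&\le C\Big\|\frac{\sqrt q}{1+z}\Big\|_2\Big(\|\nabla S(2s)f\|_2+\|z\|_4\|\nabla S(2s)f\|_4\Big)\\
&\le C\epsilon\tau^{-1/2}\big(1+(\tau/s)^{1/4}\big)\|S(s)f\|_{H^1}.
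\end{aligned}
$$

*Step 4: conclusion.* Steps 2 and 3 show that $M_{1/4}(U(t_0),\tau)\le C\epsilon\tau^{-1/4}$. Fix $\epsilon$, independent of $E$, with $C\epsilon\le\epsilon_0$. Since $\tau/2<T-t_0<\tau$, Lemma 3(ii) gives
$$\|U(T)\|_Y\le C\tau^{-1/2}\le C\,2^{6\beta^2E/\delta}\,\tau_0^{-1/2}.$$
This is (3). ∎

By Lemma 3(i), every strong solution therefore extends globally. In particular, all data in $Y\cap X_+$ generate global solutions.

## 4. Finite-energy data: proof of Theorem 1(a)

Duhamel's formula from time $t/2$, together with (3) and (7), gives

$$t^{7/8}\|\theta(t)\|_{H^{3/4}}+t^{1/2}N(U;t)\le C_E\qquad(0<t\le1)\tag{15}$$

for every strong solution. In particular, (8) holds from time $0$.

**Lemma 7.** *If $\mathcal K\subset X_+$ is compact, then $t^{1/2}N(U;t)\to0$ as $t\to0$, uniformly over all strong solutions with data in $\mathcal K$.*

*Proof.* Take such solutions $U^j$ and times $t_j\to0$. We may assume $U^j(0)\to U_0$ in $X$.

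By (3), $\|u^j_t\|_{H^1}+\|v^j_t\|_{H^{-1}}\le C_Et^{-1/2}$ for $t\le1$. Hence $u^j(t_j)\to u_0$ in $H^1$ and $v^j(t_j)\rightharpoonup v_0$ in $L^2$. Energy conservation then gives
$$\limsup_j\int\theta^j(t_j)\le\int\theta_0.$$
On the other hand, (12) bounds $\theta^j(t_j)$ from below by functions converging to $\theta_0$ in $L^1$. Therefore $\theta^j(t_j)\to\theta_0$ in $L^1$.

For every $k>0$,
$$\|\theta\|_2\le k|\Omega|^{1/2}+\|(\theta-k)_+\|_1^{1/3}\|\theta\|_4^{2/3}.$$
By (15) and $H^{1/2}\subset L^4$, we have $\|\theta^j(t)\|_4\le C_Et^{-3/4}$. Letting $j\to\infty$ and then $k\to\infty$ yields $t_j^{1/2}\|\theta^j(t_j)\|_2\to0$.

Thus $t^{1/2}\|\theta(t)\|_2\to0$ uniformly. Interpolation with (15) gives $t^{3/4}\|\theta(t)\|_{H^{1/2}}\to0$ uniformly. Also $t^{1/2}\|S(t)v_0\|_{H^1}\to0$ uniformly on compact subsets of $L^2$. Lemma 2 with $\gamma=\frac12$ completes the proof. ∎

**Lemma 8.** *For each $E$ there is $\eta\in(0,1)$ with the following property. Suppose two strong solutions of energy at most $E$ satisfy $t^{1/2}N\le\eta$ on $(0,\tau]$, where $\tau\le\eta$. Then their difference $\hat U$ satisfies*
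$$\sup_{t\le\tau}\big(\|\hat U(t)\|_X+t^{1/2}N(\hat U;t)\big)\le C_E\|\hat U(0)\|_X .$$

*Proof.* Hats denote differences. Put $d=\|\hat U(0)\|_X$ and $\rho=\sup_{t\le\tau}t^{1/2}N(\hat U;t)<\infty$. From (6), (8) and Ladyzhenskaya's inequality,
$$\|\hat u\|_{H^1}+\|\hat v\|_2+t^{1/4}\|\hat v\|_4\le C(d+\rho).$$
Each of the two solutions satisfies $t^{1/4}\|v\|_4\le C_E\eta^{1/2}$.

The available bound $\|\hat h\|_1\le C\eta\rho/t$ is not integrable at $0$. We therefore use $e=\theta+\frac12|v|^2$, which solves, in the weak Neumann sense,
$$e_t=\Delta e+\operatorname{div}J+r,$$
$$J=(\mathbb D\nabla v+\mathbb C\nabla u-\theta B-\nabla v)^Tv,\qquad r=-\mathbb C\nabla u:\nabla v .$$
Hölder's inequality gives
$$\|\hat J\|_1+\|\hat r\|_1\le C_Et^{-1/2}(d+\rho),$$
$$t^{3/4}\|\hat J\|_{4/3}+t^{1/2}\|\hat e-\hat\theta\|_2\le C_E\eta^{1/2}(d+\rho).$$
By (7),
$$\|\hat e(t)\|_2\le C_Et^{-1/2}d+C\int_0^t\Big((t-s)^{-3/4}\|\hat J\|_{4/3}+(t-s)^{-1/2}\|\hat r\|_1\Big)ds .$$
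Since $t\le\eta$, it follows that $t^{1/2}\|\hat\theta(t)\|_2\le C_E(d+\eta^{1/2}\rho)$.

Duhamel's formula for $\hat\theta$ from time $t/2$ now gives
$$t^{3/4}\|\hat\theta(t)\|_{H^{1/2}}\le Ct^{1/2}\|\hat\theta(t/2)\|_2+C\eta\rho.$$
Lemma 2 with $\gamma=\frac12$ yields $\rho\le C_E(d+\eta^{1/2}\rho)$. For small $\eta$ we conclude that $\rho\le C_Ed$. Finally,
$$\|\hat e(t)\|_1\le C_Ed+C\int_0^t\big((t-s)^{-1/2}\|\hat J\|_1+\|\hat r\|_1\big)ds\le C_Ed,$$
which bounds $\|\hat\theta\|_1$ as well. ∎

Use Lemmas 7 and 8 near $t=0$, and (3) and Lemma 3(i) afterwards. For any two strong solutions with data in a compact set $\mathcal K$, we get
$$\sup_{t\le T}\big(\|\hat U(t)\|_X+t^{1/2}\|\hat U(t)\|_Y\big)\le C(\mathcal K,T)\|\hat U(0)\|_X .$$
This proves uniqueness and continuous dependence.

For existence, approximate $U_0$ in $X$ by data in $Y\cap X_+$. The corresponding solutions are Cauchy in the norm above, and their limit is a strong solution. Together with Proposition 6, this proves parts (a) and (b). ∎

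## 5. Classical regularity: proof of Theorem 1(c)

We use the $L^p$ and Schauder theories for the Neumann heat equation and for strongly elliptic and parabolic systems with Dirichlet conditions [ADN, So]. In particular, $R$ is bounded on the subspaces of $W^{1,p}$, $W^{2,p}$ ($1<p<\infty$) and $C^{2+\alpha}$ with zero boundary values.

Fix $T$. We have $U\in C([0,T];Y)$ and
$$w_t+Aw=F:=Rv-B\nabla\theta,\qquad u_t+Ru=w .$$
The initial value $w_0=v_0+Ru_0$ lies in $C^{2+\alpha}$ and vanishes on $\partial\Omega$.

*Step 1.* Since $h\in L^\infty_tL^1$, (7) gives $\nabla\theta,F\in L^\infty_tL^p$ for all $p<2$. Given $2\le r<\infty$, the bound
$$\|S(t)\|_{L^p\to W^{1,r}}\le Ct^{-\frac12-\frac1p+\frac1r}$$
is integrable when $p$ is close to $2$. So $w\in L^\infty_tW^{1,r}$. The ODE for $u$ gives the same for $u$ and $v$. Hence $h\in L^\infty_tL^r$ for all $r<\infty$.

*Step 2.* Parabolic $L^r$ theory gives $\theta\in W^{2,1}_r$, and then $w\in W^{2,1}_r$, for all $r<\infty$. Consequently $u\in W^{1,r}(0,T;W^{2,r})$. Thus $\nabla\theta,\nabla v,h$ and $F$ are Hölder continuous on $\bar\Omega\times[0,T]$, and $v_t\in L^2$. Schauder theory gives
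$$\theta\in C^{2,1}(\bar\Omega\times[0,T]),\qquad w\in C^{2,1}(\bar\Omega\times(0,T]).$$

*Step 3.* The function $V=\int_0^tw$ solves $AV=w_0-w+\int_0^tF$. Hence $V\in C([0,T];C^{2+\alpha})$ for some $\alpha>0$. The equation $u=u_0+V-\int_0^tRu$ puts $u$ in the same space. Finally, $v=w-Ru$ and $v_t=w_t-Rv$ have the required regularity. ∎

## 6. Exponential stabilization: proof of Theorem 1(d)

Assume $E>0$ and set $\theta_\infty=E/|\Omega|$. In this section constants may depend on the solution, and $\langle\cdot\rangle$ denotes the spatial mean.

The temperature cannot vanish identically on a time interval. Otherwise $q=0$ there, hence $v=0$, $u=0$ and $E=0$. By (12) and positivity of the heat kernel, $\theta$ has a positive lower bound on $\Omega\times[a,b]$ whenever $0<a<b$.

Define
$$H=\int\ln\frac{\theta_\infty}\theta,\qquad\mathcal D=\|\nabla\ln\theta\|_2^2,\qquad W=E-\int\theta .$$
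Thus $W$ is the mechanical energy. Lemma 1 and $\int B:\nabla v=0$ give $H'\le-\mathcal D$ in distributions. Moreover,

$$\theta_\infty H=W+\int\Big(\theta-\theta_\infty-\theta_\infty\ln\frac\theta{\theta_\infty}\Big)\ge W+\|\sqrt\theta-\sqrt{\theta_\infty}\|_2^2.\tag{16}$$

For $t\ge1$, we have $\|\theta\|_2\le C$ by (3), and $\langle\theta\rangle\ge e^{\langle\ln\theta\rangle}\ge c$ by monotonicity of $H$. In particular,
$$\|\theta-\langle\theta\rangle\|_2^2\le C\|\nabla\theta\|_1^2\le C\mathcal D .$$
Let $y=\ln\theta-\langle\ln\theta\rangle$. From $e^y\le1+y+y^2(1+e^y)$ we get $\langle e^y\rangle\le1+C\|y\|_4^2\le1+C\mathcal D$. Hence
$$H=|\Omega|\Big(\ln\frac{\theta_\infty}{\langle\theta\rangle}+\ln\langle e^y\rangle\Big)\le C(W+\mathcal D).$$

In the momentum equation we may replace $\theta$ by $\theta-\langle\theta\rangle$. Testing with $v$ and with $u$ gives
$$W'\le-c\|v\|_{H^1}^2+C\mathcal D,\qquad\frac d{dt}\int u\cdot v\le-c\|u\|_{H^1}^2+C\|v\|_{H^1}^2+C\mathcal D .$$
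For small $a>0$, the quantity $\widetilde W=W+a\int u\cdot v$ is comparable to $W$ and satisfies $\widetilde W'\le-cW+C\mathcal D$. For small $b>0$, the functional $L=H+b\widetilde W$ then satisfies
$$L'\le-c(W+\mathcal D)\le-c'L .$$

By (16), $W$ and $\|\theta-\theta_\infty\|_1$ decay exponentially. By (15) and time translation, $\theta$ is bounded in $H^{3/4}$ for $t\ge1$. Interpolation gives exponential decay of $\|\theta-\theta_\infty\|_{H^{1/2}}$. Lemma 2 on $[t-1,t]$, with $\gamma=\frac12$ and $\theta-\theta_\infty$ in place of $\theta$, gives exponential decay of $\|v\|_{H^1}$. Theorem 1 is proved. ∎

## 7. Higher dimensions: proof of Theorem 2

### 7.1 Approximation

As in [W], fix an integer $m\ge(n+4)/2$. For $0<\varepsilon<1$, replace the momentum equation by

$$v_t+\varepsilon\Delta^{2m}v=\operatorname{div}(\mathbb D\nabla v+\mathbb C\nabla u-\theta B),\qquad v(t)\in H_0^{2m}.\tag{17}$$

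Take data $u_0^\varepsilon,v_0^\varepsilon\in C_c^\infty(\Omega)$ and smooth $\theta_0^\varepsilon>0$, constant near $\partial\Omega$. Choose them so that $U_0^\varepsilon\to U_0$ in $X$ and $\ln\theta_0^\varepsilon\to\ln\theta_0$ in $L^1$.

This problem is locally solvable by contraction in $H_0^{2m}\times H_0^{2m}\times C(\bar\Omega)$. Indeed, $h$ is locally Lipschitz into $C(\bar\Omega)$, and the right side of (17) is bounded and linear into $H^{-1}$. The semigroup of $\varepsilon\Delta^{2m}$ maps $H^{-1}$ to $H_0^{2m}$ with the integrable bound $C_\varepsilon t^{-\frac12-\frac1{4m}}$.

The solution satisfies

$$E(U(t))+\varepsilon\int_0^t\|\Delta^mv\|_2^2=E(U_0^\varepsilon).\tag{18}$$

Thus $\nabla v\in L^2_tL^\infty$. The maximum principle bounds $\theta$ above, and away from zero, on bounded time intervals. Since (17) is linear, the solution is global. By Schauder theory, $\theta$ is of class $C^{2,1}$.

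### 7.2 The $L\log L$ estimate

The approximate solutions satisfy

$$\partial_t\ln\theta=\Delta\ln\theta+|\nabla\ln\theta|^2+q/\theta-\operatorname{div}(Bv).\tag{19}$$

Let $\Phi>0$ solve $\Phi_t=\Delta\Phi+g$ with Neumann conditions, and put $y=\ln(\theta/\Phi)$. Integration by parts in (19) gives

$$\frac d{dt}\int\Phi y=\int\Big(g\,(y-1)+\Phi|\nabla y|^2+e^{-y}q+v\cdot B\nabla\Phi\Big).\tag{20}$$

**Proposition 9.** *Let $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$. Then*
$$\int_{t_0}^{t_0+1}\!\!\int\chi\,\theta\ln\theta\le C,$$
*where $C$ depends on $\chi$ and the energy bound, but not on $\varepsilon$ or $t_0\ge0$.*

*Proof.* Translate $t_0$ to $0$. Below, "bounded" means bounded in terms of the energy and the cutoffs.

*Step 1: reduction.* In (20) take $g=\chi\theta$ and the constant initial value $\Phi(0)=\min\{1,\min_{\bar\Omega}\theta(0)\}$. Then $y(0)\ge0$, and $\Phi y\le\theta$ always. Hence

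$$\int_0^1\!\!\int\chi\theta\ln\frac\theta\Phi\le C+\Big|\int_0^1\!\!\int v\cdot B\nabla\Phi\Big|.\tag{21}$$

Let $p=n/(n-1)$. Since $\|P(t)\|_{L^1\to L^p}\le Ct^{-1/2}$, the function $\Phi$ is bounded in $L^\infty_tL^p$. Young's inequality gives
$$\theta\ln\Phi\le\tfrac1p\,(\theta\ln\theta+\Phi^p).$$
As $p>1$, it suffices to bound the last integral in (21).

*Step 2: passage to the whole space.* Let $\mathcal Gf$ be the solution of $(\partial_t-\Delta)\mathcal Gf=f$ on $\mathbb R^n\times(0,1)$ with zero initial value. By the Fourier transform, $\mathcal G:L^2_tH^{s-2}\to L^2_tH^s$ is bounded for every $s$.

The difference $Z=\Phi-\mathcal G(\chi\theta)$ solves the homogeneous heat equation in $\Omega$. Its initial value is bounded. Its Neumann data are bounded too, because $\operatorname{supp}\chi$ has positive distance from $\partial\Omega$. The usual energy estimate bounds $\nabla Z$ in $L^2(\Omega\times(0,1))$.

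Extend $v$ by zero, and let $Q=(1+\varepsilon\Delta^{2m})^{-1/2}$ on $\mathbb R^n$. By (18), $Q^{-1}v$ is bounded in $L^2_{t,x}$. It remains to bound $QB\nabla\mathcal G(\chi\theta)$ in $L^2_{t,x}$.

*Step 3: the momentum equation.* For any $\zeta\in C_c^\infty(\Omega)$,

$$B\nabla Q\mathcal G(\zeta\theta)=Q\mathcal G(\zeta B\nabla\theta)+Q\mathcal G(\theta B\nabla\zeta).\tag{22}$$

By (17),
$$\zeta B\nabla\theta=-\partial_t(\zeta v)+\zeta\operatorname{div}(\mathbb D\nabla v+\mathbb C\nabla u)-\varepsilon\zeta\Delta^{2m}v .$$
The image under $Q\mathcal G$ of each of these three terms is bounded in $L^2_{t,x}$:

- For the first, $\mathcal G\partial_t(\zeta v)=\zeta v-e^{t\Delta}(\zeta v(0))+\Delta\mathcal G(\zeta v)$.
- The second is bounded in $L^2_tH^{-2}$.
- The third is $O(\varepsilon^{1/2})$ in $L^2_tH^{-2m}$ by (18), while $\|Q\|_{H^{-2m}\to L^2}\le C\varepsilon^{-1/2}$.

So the first term on the right of (22) is bounded in $L^2_{t,x}$.

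If $n\le3$, so is the second, because $\|e^{t\Delta}\|_{L^1\to L^2}\le Ct^{-n/4}$ is integrable.

If instead $B$ is invertible, we iterate. For every cutoff $\zeta$, the function $Q\mathcal G(\zeta\theta)$ is bounded in $L^2_tH^{-n}$, since $L^1\subset H^{-n}$. If it is bounded in $L^2_tH^k$ for all cutoffs and $k\le0$, then (22) bounds it in $L^2_tH^{k+1}$. After finitely many steps we reach $L^2_tH^1$. ∎

### 7.3 Existence

Write $U_\varepsilon$ for the approximations. Integrating (19) and using (18) bounds

- $\ln\theta_\varepsilon$ in $L^\infty(0,\infty;L^1)$, and
- $\nabla\ln\theta_\varepsilon$ and $Z_\varepsilon:=\theta_\varepsilon^{-1/2}\mathbb D^{1/2}\nabla v_\varepsilon$ in $L^2(\Omega\times(0,\infty))$.

By (19), $\partial_t\ln\theta_\varepsilon$ is then bounded in $L^1(0,T;(H^n)^*)$.

By the Aubin–Lions–Simon lemma, along a subsequence $\ln\theta_\varepsilon\to\ln\theta$ a.e. and in $L^2(\Omega\times(0,T))$ for every $T$. We may also assume that $u_\varepsilon$ and $v_\varepsilon$ converge weakly-$*$ in their energy spaces, and that $Z_\varepsilon\rightharpoonup Z$ in $L^2$.

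Proposition 9 and Vitali's theorem give $\theta_\varepsilon\to\theta$ in $L^1(\Omega'\times(0,T))$ for every compact $\Omega'\subset\Omega$. We can therefore pass to the limit in (17) with no defect. The same convergence identifies $\mathbb D^{1/2}\nabla v=\sqrt\theta\,Z$. Lower semicontinuity and Fatou's lemma give (4), (5) and the energy inequality. This proves (a).

### 7.4 Large times

By (4), $\langle\ln\theta\rangle$ agrees a.e. with a nondecreasing function. It is bounded above, so it has a limit $\ln\theta_\infty$. Poincaré's inequality gives
$$\ln\theta(t+\cdot)\to\ln\theta_\infty\quad\text{in }L^2(\Omega\times(0,1)).$$
Together with (5), this proves the local $L^1$ convergence.

Integrating the momentum equation over $(t,t+1)$ bounds $B\nabla\int_t^{t+1}\theta$ in $H^{-1}(\Omega)$, uniformly in $t$. If $B$ is invertible, the Lions–Nečas inequality $\|f-\langle f\rangle\|_2\le C\|\nabla f\|_{H^{-1}}$ bounds $\int_t^{t+1}\theta$ in $L^2(\Omega)$. Thus
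$$\int_t^{t+1}\!\!\int_{\Omega\setminus\Omega'}\theta\le C|\Omega\setminus\Omega'|^{1/2},$$
and the convergence holds on all of $\Omega$.

Now let $\mathbb D$ satisfy (2). The translates $u(t+\cdot)$ are precompact in $C([0,1];L^2)$ and bounded in $L^\infty_tH_0^1$. Moreover,
$$\int_t^{t+1}\!\!\int\sqrt q\le\Big(E(U_0)\int_t^{t+1}\!\!\int\frac q\theta\Big)^{1/2}\to0 .$$
By Korn's inequality, each limit $u_*$ is independent of time. Passing to the limit in the momentum equation gives $\operatorname{div}\mathbb C\nabla u_*=0$, so $u_*=0$. This proves (b).

### 7.5 Weak–strong uniqueness

Let $\tilde U$ be the classical solution, put $y=\ln(\theta/\tilde\theta)$, and define

$$
\begin{aligned}
\mathcal H&=\int\Big(\tfrac12|v-\tilde v|^2+\tfrac12\mathbb C\nabla(u-\tilde u):\nabla(u-\tilde u)+\tilde\theta(e^y-1-y)\Big)\\
&=E(U)+E(\tilde U)-2\int\tilde\theta-\int\tilde\theta y-\int(v\cdot\tilde v+\mathbb C\nabla u:\nabla\tilde u).
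\end{aligned}
$$

The stress of $U$ is integrable, so a boundary cutoff shows that $\tilde v$ is an admissible test function. The last integral in the second line therefore has derivative
$$\int\big(-2\mathbb D\nabla v:\nabla\tilde v+\theta B:\nabla\tilde v-v\cdot B\nabla\tilde\theta\big).$$
By (4), the time-integrated form of (20) holds with "$\ge$" for $\Phi=\tilde\theta$ and $g=\tilde h$. Using also the energy inequality, we obtain for a.e. $t$

$$
\begin{aligned}
\mathcal H(t)&\le\int_0^t\!\!\int\Big(2\mathbb D\nabla v:\nabla\tilde v-e^{-y}q-\theta B:\nabla\tilde v-\tilde h(1+y)\Big)\\
&\le\int_0^t\!\!\int\tilde h\,(e^y-1-y).
\end{aligned}
$$

The second step uses $2\mathbb D\nabla v:\nabla\tilde v\le e^{-y}q+e^y\tilde q$. The last expression is at most $\|\tilde h/\tilde\theta\|_\infty\int_0^t\mathcal H$, so Gronwall's inequality gives $\mathcal H=0$. Theorem 2 is proved. ∎
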